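\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}

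\begin{document}
\title[Generation of the lowest Hodge piece]{Global generation of the lowest Hodge piece without normal crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the relative Fujita conjecture for Saito's $S$-sheaf and for direct images of pluricanonical bundles, with no assumption on the degeneracy locus. Over a smooth projective base of dimension $n$, we prove generation outside codimension three with a bound that depends only on $n$ and, linearly, on an index $e$ computed at the generic points of divisors. On surfaces the bound for the $S$-sheaf is $e+2$. In particular, the conjecture of Popa and Schnell holds over surfaces for all morphisms which are log canonical in codimension one. Examples show that the linear dependence on $e$ is necessary, and that no bound in terms of $n$ and $e$ exists in codimension three.
\end{abstract}

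\maketitle

\section{Introduction}
Saito's $S$-sheaf \cite{Sai} is the lowest Hodge piece of a pure Hodge module. Its basic examples are the canonical bundle and the sheaves $R^qf_\ast\omega_Y$ studied by Koll\'ar \cite{Kol86}. For the canonical bundle, Han \cite{Han} recently obtained a linear bound in Fujita's freeness conjecture, and a proof of the conjecture itself is given in \cite{OAI}. Kawamata \cite{Kaw} proposed a version for $R^qf_\ast\omega_Y$ when $f$ degenerates along a normal crossing divisor. Popa and Schnell formulated a pluricanonical version without this hypothesis.

\begin{conj}[Popa--Schnell \cite{PS}]\label{conj_PS}
Let $f:Y\to X$ be a surjective morphism of smooth projective varieties, $n=\dim X$, and let $L$ be an ample line bundle on $X$. Then $f_\ast\omega_Y^{\otimes k}\otimes L^m$ is globally generated for all $k\geq1$ and $m\geq k(n+1)$.
\end{conj}

They proved it when $L$ is globally generated. For arbitrary $L$, effective generation at general points or at regular values was obtained by Dutta \cite{Dut}, Deng \cite{Den}, Dutta--Murayama \cite{DM} and Iwai \cite{Iwa}. Along a normal crossing degeneracy locus there are the results of Kawamata \cite{Kaw} in dimension at most four, and those of Shentu--Zhao \cite[\S7]{SZ} for all $S$-sheaves. This paper treats arbitrary degeneracy loci. We find that up to codimension two the problem is controlled by one integer, which does not see the singularities of the degeneracy locus, and that this ceases to be true in codimension three.

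Let $X$ be a smooth projective variety of dimension $n\geq2$ and $L$ an ample line bundle. Let $\bV$ be an $\bR$-polarized variation of Hodge structure on a Zariski open subset of $X$. Near a general point of a prime divisor $\{z=0\}$ of $X$, the sheaf $S(IC_X(\bV))\otimes\omega_X^{-1}$ has a frame whose Hodge norms are $|z|^{-\beta_\nu}$ up to logarithmic factors, where $\beta_\nu\in[0,1)$ (see \S\ref{sec_S}). We call the $\beta_\nu$ the \emph{exponents} along the divisor. For a positive integer $e$, we say that $\bV$ has \emph{index at most $e$} if
$$\beta_\nu\leq1-\frac1e\quad\text{for all exponents along all prime divisors of }X.$$
Exceptional divisors over $X$ play no role in this definition. The index is at most $e$ if the eigenvalues of the local monodromies around the prime divisors of $X$ are roots of unity of order at most $e$. In particular it is $1$ if these monodromies are unipotent. Our main theorem is the following.

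\begin{thm}[=Corollary \ref{cor_S}]\label{thm_A}
Assume that $\bV$ has index at most $e$.
\begin{enumerate}
\item If $s\geq0$ and $m\geq10\cdot3^sn^4e$, then $S(IC_X(\bV))\otimes L^m$ generates $s$-jets outside a Zariski closed subset of codimension at least $3$.
\item If $n=2$ and $m\geq e+2$, then $S(IC_X(\bV))\otimes L^m$ is globally generated.
\end{enumerate}
\end{thm}

The bounds do not involve the rank of $\bV$ or the number of local generators of the $S$-sheaf, which can be arbitrarily large in codimension two. In contrast with \cite[Theorem 7.4]{SZ}, no additional twist by $\omega_X$ is used. For trivial $\bV$, part (2) is Fujita's freeness conjecture for surfaces, due to Reider \cite{Rei}.

\subsection{Application to direct images}
We say that a surjective morphism $f:Y\to X$ of smooth projective varieties has \emph{index at most $e$} if $(Y,\frac1ef^\ast\Sigma)$ is log canonical over the generic point of every prime divisor $\Sigma\subset X$. This holds if, over these generic points, $f^\ast\Sigma$ has normal crossing support and multiplicities at most $e$.

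\begin{thm}[=Theorem \ref{thm_pluri}]\label{thm_B}
Assume that $f$ has index at most $e$, and let $k\geq1$.
\begin{enumerate}
\item If $m\geq10kn^4e$, then $f_\ast\omega_Y^{\otimes k}\otimes L^m$ is generated by global sections outside a Zariski closed subset of codimension at least $3$.
\item If $n=2$ and $m\geq k(e+2)$, then $f_\ast\omega_Y^{\otimes k}\otimes L^m$ is globally generated.
\end{enumerate}
In particular, Conjecture \ref{conj_PS} is true for morphisms of index $1$ onto a surface.
\end{thm}

For higher direct images we obtain a bound in terms of a Betti number of the general fibre, with no condition at all on the singular fibres (Corollary \ref{cor_betti}).

\subsection{Optimality}
Neither the index nor the restriction on the codimension can be removed.

\begin{thm}[=Propositions \ref{prop_ex2} and \ref{prop_ex3}]\label{thm_C}\
\begin{enumerate}
\item For every $e\geq4$ there are a polarized smooth surface $(X,L)$ and a variation $\bV$ of index at most $e$ such that $S(IC_X(\bV))\otimes L^m$ is not globally generated for any $m\leq e/4-2$.
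\item For every $m_0$ there are a polarized smooth threefold $(X,L)$ and an elliptic fibration $f:Y\to X$ of index $1$ such that $f_\ast\omega_Y\otimes L^m$ is not globally generated for any $m\leq m_0$. Here $f_\ast\omega_Y$ is the $S$-sheaf of a variation of index $1$.
\end{enumerate}
\end{thm}

Thus Conjecture \ref{conj_PS} is false as stated. Both examples start from curves of small degree and large multiplicity, as in Miranda's examples of small Seshadri constants \cite[Example 5.2.1]{Laz}.

The proof of Theorem \ref{thm_A} uses the multiplier $S$-sheaves of \cite{SZ}. Let $y$ be a very general point of a subvariety $Z$ of codimension two, and consider all sections of a power of $L$ with a prescribed multiplicity at $y$. By counting conditions, we show that near $y$ their base ideal is too mild to change the $S$-sheaf outside $Z$. The problem is thereby moved to $Z$, on which $y$ is a very general point. The count relies on the differentiation method of Ein--K\"uchle--Lazarsfeld \cite{EKL} and on a version with boundary of the colength inequality of de Fernex--Ein--Musta\c t\u a \cite{dFEM}. Theorem \ref{thm_B} then follows by the minimal twist argument of \cite{PS}.

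\begin{rmk}
We do not expect the factor $n^4$ to be optimal. For trivial $\bV$ and $s=1$, Theorem \ref{thm_A} concerns the separation of tangent vectors by $\omega_X\otimes L^m$. Our method does not reach points of codimension three in this case either, so it does not settle Fujita's very ampleness conjecture.
\end{rmk}

{\bf Conventions and Notations:}
\begin{itemize}
\item Varieties are irreducible and defined over $\bC$. Throughout, $X$ is smooth projective of dimension $n\geq2$ and $L$ is ample. The ideal sheaf of a point $x$ is $\fm_x$.
\item A coherent sheaf $\sF$ \emph{generates $s$-jets} at $x$ if $H^0(X,\sF)\to\sF/\fm_x^{s+1}\sF$ is surjective. This is a Zariski open condition on $x$, as one sees from the sheaf of principal parts. For $s=0$ it means that $\sF$ is generated at $x$.
\item If an ideal $\fa$ has local generators $f_i$, we write $|\fa|^2=\sum|f_i|^2$. Multiplier ideals are denoted by $\sI(\cdot)$.
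\item For a closed subset $Z\ni x$, the Seshadri constant $\varepsilon(L|_Z;x)$ is the infimum of $(L\cdot C)/\mult_xC$ over the integral curves $C\subset Z$ through $x$. It is $\infty$ if $Z=\{x\}$.
\end{itemize}

\section{Preliminaries on multiplier $S$-sheaves}
\subsection{The $S$-sheaf and its multiplier subsheaves}\label{sec_S}
Let $S(\bV)$ be the smallest nonzero piece of the Hodge filtration of $\bV$. For a quasi-psh function $\varphi$, the sheaf $S(IC_X(\bV),\varphi)$ consists of the holomorphic $S(\bV)$-valued $n$-forms on the domain of $\bV$ which are locally square integrable on $X$ for the Hodge metric and the weight $e^{-\varphi}$. We use three facts from \cite{SZ}.

\begin{enumerate}
\item[(S1)] One has $S(IC_X(\bV),0)=S(IC_X(\bV))$, and these sheaves are compatible with pushforward by proper birational morphisms \cite[Theorem 4.10, Proposition 4.3]{SZ}.
\item[(S2)] Suppose that $\bV$ is defined outside a normal crossing divisor, given locally by $z_1\cdots z_r=0$. Then $S(IC(\bV))\otimes\omega^{-1}$ has a local frame $(v_\nu)$ such that, up to constants,
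$$\prod_j|z_j|^{-2\beta_{\nu j}}\lesssim|v_\nu|^2\lesssim\prod_j|z_j|^{-2\beta_{\nu j}-\eta}\quad\text{for all }\eta>0.$$
Here $\beta_{\nu j}\in[0,1)$, and $\exp(-2\pi\sqrt{-1}\beta_{\nu j})$ is an eigenvalue of the monodromy around $z_j=0$. A combination $\sum f_\nu v_\nu$ with measurable coefficients is locally square integrable if and only if each of its terms is \cite[Proposition 2.5]{SZ}.
\item[(S3)] Let $g:Y\to X'$ be a surjective morphism of projective varieties, and let $\bV$ be defined on a Zariski open subset of $Y$. If a line bundle $(M,e^{-\varphi}h)$ has $g$-positive curvature current, then $R^ig_\ast(S(IC_Y(\bV),\varphi)\otimes M)=0$ for $i>0$ \cite[Theorem 1.2]{SZ}. We allow $X'$ to be a point.
\end{enumerate}
We also use Koll\'ar's theorem in the following form \cite[Theorem 10.19]{Kol95}.
\begin{enumerate}
\item[(K)] Let $g:Y\to X'$ be a surjective morphism of smooth projective varieties. Let $M\sim_\bQ K_Y+\Delta+g^\ast N$ be a line bundle, where $(Y,\Delta)$ is klt and $N$ is a nef and big $\bQ$-divisor. Then all $R^jg_\ast M$ are torsion free, and $H^i(X',g_\ast M)=0$ for $i>0$.
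\end{enumerate}

\subsection{Multiplier systems}
The next definition lets us treat $S$-sheaves and pluricanonical direct images together.

\begin{defn}\label{defn_system}
A \emph{multiplier system of level $a\in\bR$} is a coherent sheaf $\sF$ on $X$ with subsheaves $\sF(\fa_1^{c_1}\cdots\fa_r^{c_r})$, indexed by formal products of nonzero ideal sheaves with real exponents $c_i\geq0$, which satisfy the following conditions.
\begin{enumerate}
\item[(M1)] Given $\fa_1,\dots,\fa_r$, there are a surjective morphism $g:Y\to X$ from a smooth projective variety, a simple normal crossing divisor $E=\sum E_j$ on $Y$, and locally free sheaves $\sS(\Theta)\subset\sS(0)$ for the effective $\bR$-divisors $\Theta$ supported on $E$, with these properties. First, $\fa_i\sO_Y=\sO_Y(-A_i)$ with $A_i$ supported on $E$, and
$$\sF=g_\ast\sS(0),\qquad\sF\Big(\prod\fa_i^{c_i}\Big)=g_\ast\sS\Big(\sum c_iA_i\Big).$$
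Second, locally on $Y$ there are a frame $(u_\nu)$ of $\sS(0)$ and $\bR$-divisors $B_\nu$ supported on $E$, with coefficients in $[0,1)$, such that
\begin{equation}\label{eq_frame}
\sS(\Theta)=\bigoplus_\nu\sO_Y(-\lfloor\Theta+B_\nu\rfloor)u_\nu\quad\text{for all }\Theta.
\end{equation}
\item[(M2)] In (M1), the sheaves $R^1g_\ast\sS(\sum c_iA_i)$ are torsion free.
\item[(M3)] If each $\fa_i\otimes L^{p_i}$ is globally generated and $m>a+\sum c_ip_i$, then $\sF(\prod\fa_i^{c_i})\otimes L^m$ has no higher cohomology.
\item[(M4)] $\sF(\fm_x^{n+s})\subset\fm_x^{s+1}\sF$ for all $x\in X$ and all integers $s\geq0$.
\end{enumerate}
The system has \emph{index at most $e$ at $z\in X$} if there are local coordinates $z_1,\dots,z_n$ centered at $z$ such that $\sF(\fa^c)_z=\sF_z$ whenever
\begin{equation}\label{eq_index}
|z_1|^{-2(1-1/e)}|\fa|^{-2c}
\end{equation}
is integrable near $z$.
\end{defn}

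By \eqref{eq_frame}, a small increase of the exponents does not change $\sF(\prod\fa_i^{c_i})$. Note also that if \eqref{eq_index} is integrable, then it remains so after multiplication by $|z_1|^{-\eta}$ for small $\eta>0$. This is seen on a log resolution.

\begin{prop}\label{prop_hodge}
The sheaves $S(IC_X(\bV),\sum c_i\log|\fa_i|^2)$ form a multiplier system of level $0$ on $\sF=S(IC_X(\bV))$. If $\bV$ has index at most $e$, then the system has index at most $e$ outside a closed subset $\Lambda$ of codimension at least $2$.
\end{prop}
\begin{proof}
Let $g:Y\to X$ be a sequence of blow-ups which is a log resolution of the $\fa_i$ and of the complement of the domain of $\bV$. Let $\sS(\Theta)$ be the multiplier $S$-sheaf on $Y$ of a weight with divisorial singularities $\Theta$. Then (M1) follows from (S1) and (S2), and (M3) follows from (S3).

Choose an effective exceptional divisor $R$ with $-R$ relatively ample, and let $\Theta=\sum c_iA_i$. For small $\eta>0$ we have $\sS(\Theta)=\sS(\Theta+\eta R)$, and $-\Theta-\eta R$ is $g$-ample. So (S3) gives $R^ig_\ast\sS(\Theta)=0$ for $i>0$, which proves (M2).

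Property (M4) is Skoda's theorem, and we recall the usual argument \cite[\S9.6]{Laz}. Let $\sigma:\widetilde X\to X$ be the blow-up of $x$, with exceptional divisor $H$. Choose $g=\sigma\circ\tilde g$ and put $\widetilde\sF=\tilde g_\ast\sS(0)$. Then $\sF(\fm_x^j)=\sigma_\ast\widetilde\sF(-jH)$ for integers $j\geq0$. The vanishing just proved, applied to $g$ and to $\tilde g$, gives
\begin{equation}\label{eq_local_van}
R^i\sigma_\ast\widetilde\sF(-jH)=0,\quad i>0,\ j\geq0.
\end{equation}
Local coordinates at $x$ generate $\sO(-H)$. Their Koszul complex yields an exact complex with terms $\bigwedge^i\bC^n\otimes\widetilde\sF(-(j-i)H)$, $0\leq i\leq n$. For $j\geq n$ it stays exact after applying $\sigma_\ast$, by \eqref{eq_local_van}. Hence $\sF(\fm_x^j)=\fm_x\sF(\fm_x^{j-1})$ for $j\geq n$, and (M4) follows.

Finally, choose $\Lambda$ so that on $X\setminus\Lambda$ the variation is defined outside a smooth divisor. At a point of this divisor, let $z_1$ be its equation and apply the upper bound in (S2). At the other points the Hodge metric is smooth, and any coordinates will do.
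\end{proof}

\begin{prop}\label{prop_geom}
Let $f:Y\to X$ have index at most $e$. There is a closed subset $\Lambda\subset X$ of codimension at least $2$ with the following property. Suppose that $f_\ast\omega_Y^{\otimes k}\otimes L^l$ is nonzero and is generated by global sections on a nonempty Zariski open set $U$. Then there is a multiplier system $\sF\subset f_\ast\omega_Y^{\otimes k}$ of level $\frac{k-1}kl$ which equals $f_\ast\omega_Y^{\otimes k}$ on $U$ and has index at most $e$ on $U\setminus\Lambda$.
\end{prop}
\begin{proof}
Let $\fb$ be the base ideal of $|kK_Y+lf^\ast L|$. Put $\kappa=\frac{k-1}k$ and
$$\sF\Big(\prod\fa_i^{c_i}\Big)=f_\ast\Big(\omega_Y^{\otimes k}\otimes\sI\big(\fb^\kappa\prod(\fa_i\sO_Y)^{c_i}\big)\Big).$$
Let $\pi:Y'\to Y$ be a log resolution of all these ideals, with $\fb\sO_{Y'}=\sO(-B)$. Then (M1) holds with $g=f\circ\pi$ and
$$\sS(\Theta)=\sO_{Y'}\big(K_{Y'}+(k-1)\pi^\ast K_Y-\lfloor\Theta+\kappa B\rfloor\big).$$
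For (M2) and (M3) we may take the $c_i$ rational. With $\Theta=\sum c_iA_i$, the line bundle $\sS(\Theta)\otimes g^\ast L^m$ is $\bQ$-linearly equivalent to
$$K_{Y'}+\{\Theta+\kappa B\}+P+\Big(m-\kappa l-\sum c_ip_i\Big)g^\ast L,$$
where $P=\kappa(k\pi^\ast K_Y+lg^\ast L-B)+\sum c_i(p_ig^\ast L-A_i)$ is semiample. We absorb $P$ into a klt boundary, and (K) gives (M2) and (M3). In the same way, (K) applied to $\tilde g:Y'\to\widetilde X$ shows that $\widetilde\sF(-jH)\otimes\sigma^\ast L^m$ has no higher cohomology for $m\gg0$. This gives \eqref{eq_local_van}, and hence (M4).

Over $U$, every local section $u$ of $f_\ast\omega_Y^{\otimes k}$ satisfies $|u|\lesssim|\fb|$. Therefore $\sF=f_\ast\omega_Y^{\otimes k}$ on $U$. For the same reason, $\sF(\fa^c)_z=\sF_z$ for $z\in U$ as soon as $|\fa|^{-2c}$ is integrable near $z$ against the direct image of a smooth volume form $dV_Y$.

Let $\Sigma$ be a reduced divisor outside which $f$ is smooth, and take a log resolution of $f^\ast\Sigma$ that is an isomorphism over $X\setminus\Sigma$. By generic smoothness, there is a closed subset $\Lambda$ of codimension at least $2$ outside which $\Sigma$ is smooth and all strata of its preimage are smooth over $\Sigma$. Let $z\in\Sigma\setminus\Lambda$, with $\Sigma=\{z_1=0\}$ locally. On the resolution there are local coordinates which include $w_1,\dots,w_r,z_2,\dots,z_n$, such that $z_1=\prod w_i^{a_i}$ and $dV_Y$ has density comparable to $\prod|w_i|^{2k_i}$. The assumption on $f$ says that $k_i+1\geq a_i/e$.

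In the variables $t_i=-\log|w_i|^2$, the radial part of this measure is $\exp(-\sum(k_i+1)t_i)\prod dt_i$. Its image under $t=\sum a_it_i$ is at most a constant times $t^{r-1}\exp(-t/e)\,dt$. So $f_\ast dV_Y$ has density $O(|z_1|^{-2(1-1/e)-\eta})$ for every $\eta>0$. Outside $\Sigma$ the density is locally bounded. This proves the assertion on the index.
\end{proof}

\section{Preliminaries on local positivity}
\subsection{Seshadri constants in codimension one}
We recall the main result of \cite{EKL}.

\begin{thm}[Ein--K\"uchle--Lazarsfeld]\label{thm_EKL}
An ample line bundle on a projective variety of dimension $d\geq1$ has Seshadri constant at least $1/d$ outside a countable union of proper subvarieties.
\end{thm}

Fix an integer $q_0$ such that $q_0L-K_X$ is ample.

\begin{lem}\label{lem_jets}
Let $x_1,\dots,x_M\in X$ be distinct points with $\varepsilon(L;x_i)\geq\varepsilon_0>0$. If $(q-q_0)\varepsilon_0\geq M(j+n)$, then $H^0(X,L^q)\to\bigoplus_iL^q\otimes\sO_X/\fm_{x_i}^j$ is surjective.
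\end{lem}
\begin{proof}
Blow up the points, with exceptional divisors $H_i$. Each class $L-\varepsilon_0H_i$ is nef, and so is their average. Hence $(q_0L-K_X)+(q-q_0)L-(j+n-1)\sum H_i$ is nef and big. Now apply the Kawamata--Viehweg vanishing theorem.
\end{proof}

For surfaces, a sharper form of the next statement is due to Ein--Lazarsfeld \cite{EL}.

\begin{prop}\label{prop_seshadri}
There is a countable family $\sB$ of subvarieties of $X$ of codimension at least $2$ such that $\varepsilon(L;x)\geq\frac1{3n^2}$ for every $x$ outside their union.
\end{prop}
\begin{proof}
The pointed integral curves $(C,x)$ with $L\cdot C<\frac1{3n^2}\mult_xC$ form countably many families $(C_t,x_t)_{t\in T}$, with $T$ smooth, affine and irreducible. It suffices to show that in each family the closure $D$ of $\{x_t\}$ has codimension at least $2$. By Theorem \ref{thm_EKL}, $D\neq X$.

Suppose that $D$ is a divisor, and let $V\subset X\times T$ be the total space of the curves. By Theorem \ref{thm_EKL} applied to $D$, the general $C_t$ is not contained in $D$. Since $V$ is irreducible, it dominates $X$.

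We have $(2^{1/n}-1)/(2n)\geq(\log2)/(2n^2)>1/(3n^2)$. So we can choose rational numbers $0<\alpha<\beta$ with
$$\alpha<\frac1{2n},\qquad\beta^n<2\alpha^n,\qquad\beta-\alpha>\frac1{3n^2}.$$
Let $p$ be large and divisible. After shrinking $T$, it has \'etale coordinates, and the spaces $W_t=H^0(X,L^p\otimes\fm_{x_t}^{p\beta})$ form a subbundle of the trivial bundle with fibre $H^0(X,L^p)$.

For a very general $t_0$, the curve $C_{t_0}$ contains two points at which the Seshadri constant of $L$ is at least $1/n$. By Lemma \ref{lem_jets}, vanishing to order $p\alpha$ at both points imposes $2\binom{p\alpha+n-1}n$ independent conditions. This number exceeds $\binom{p\beta+n-1}n\geq\operatorname{codim}W_{t_0}$. Thus some element of $W_{t_0}$ has order less than $p\alpha$ at a point of $C_{t_0}$. Extend it to a section $u$ of the bundle $(W_t)$. As a section of $L^p$ on $X\times T$, it has order at least $p\beta$ along the graph of $t\mapsto x_t$, and order less than $p\alpha$ along $V$.

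We now differentiate as in \cite[\S2]{EKL}. Since $V\to X$ is generically smooth, the $T$-directions span the normal space of $V$ at a general point. So a suitable derivative $u'$ of $u$ in these directions, of order less than $p\alpha$, does not vanish identically on $V$. It has order at least $p(\beta-\alpha)$ along the graph. Restricting $u'$ to a general $C_t$ gives $L\cdot C_t\geq(\beta-\alpha)\mult_{x_t}C_t$, a contradiction.
\end{proof}

\subsection{A colength estimate}
The proof of the following lemma adapts that of \cite{dFEM}. The point is that the boundary costs only one factor $e$.

\begin{lem}\label{lem_colength}
Let $\fa\subset\sO_{\bC^n,0}$ be a nonzero ideal and let $p,e$ be positive integers. If $|z_1|^{-2(1-1/e)}|\fa|^{-2/p}$ is not integrable near $0$, then
$$\dim\sO/(\fa+\fm^{n^2p})\geq\frac1e\cdot\frac{(np)^n}{n!\,(1+1/n)^n}.$$
\end{lem}
\begin{proof}
Order the monomials by degree and then lexicographically, and let $\operatorname{in}(f)$ be the least monomial occurring in $f$. Choose $f_1,\dots,f_r\in\fa$ whose initial monomials $z^{\alpha_1},\dots,z^{\alpha_r}$ generate $\operatorname{in}(\fa)$. There is a vector $\omega$ of positive integers such that $z^{\alpha_i}$ is the unique monomial of least $\omega$-weight in $f_i$, for every $i$. The functions
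$$f_i(z,\tau)=\tau^{-\omega\cdot\alpha_i}f_i(\tau^{\omega_1}z_1,\dots,\tau^{\omega_n}z_n)$$
are holomorphic, and $f_i(z,0)$ is a nonzero multiple of $z^{\alpha_i}$.

If $|z_1|^{-2(1-1/e)}(\sum|f_i(z,\tau)|^2)^{-1/p}$ were integrable near $z=0$ for $\tau=0$, then the Ohsawa--Takegoshi theorem and Fubini's theorem would give the same for some $\tau\neq0$. After rescaling $z$, this contradicts the hypothesis. So the integral diverges for $\tau=0$. Put $b=(1/e,1,\dots,1)$. In logarithmic polar coordinates, the divergence gives a nonzero $w\in\bR_{\geq0}^n$ with $w\cdot\alpha_i\geq p\,w\cdot b$ for all $i$.

Normalize $w\cdot b=n$, and consider the simplex
$$P=\Big\{\xi\in\bR^n_{\geq0}\ \Big|\ \sum_j\Big(w_jb_j+\frac1n\Big)\frac{\xi_j}{b_j}<np\Big\}.$$
Every $\xi\in P$ satisfies $w\cdot\xi<np$ and $\sum\xi_j<n^2p$. So the monomials given by the lattice points of $P$ lie outside $\operatorname{in}(\fa)$ and have degree less than $n^2p$. They are therefore linearly independent modulo $\fa+\fm^{n^2p}$. Their number is at least
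$$\operatorname{vol}P=\frac{(np)^n\prod b_j}{n!\prod(w_jb_j+1/n)},$$
and $\prod(w_jb_j+1/n)\leq(1+1/n)^n$ by the inequality of arithmetic and geometric means.
\end{proof}

\section{Lifting sections of a multiplier system}
Let $\sF$ be a multiplier system of level $a$. Fix $x\in X$, a trivialization of $L$ near $x$, and a nonzero $\bC$-linear functional
$$\lambda:\sF_x\to\bC,\qquad\lambda(\fm_x^{s+1}\sF_x)=0.$$
The sheaf $\sF\otimes L^m$ generates $s$-jets at $x$ if and only if every such $\lambda$ is nonzero on some global section. We apply $\lambda$ to subsheaves of $\sF$ through their stalks at $x$.

Let $\fa\subset\fm_x$ be a nonzero ideal such that $\fa\otimes L^p$ is globally generated. By (M4) and \eqref{eq_frame}, there is a least $c>0$ with $\lambda(\sF(\fa^c))=0$, and
$$q:=c\cdot\ord_x\fa\leq n+s.$$

\begin{prop}\label{prop_lift}
Let $Z\subsetneq X$ be a nonempty closed subset, all of whose components contain $x$. Assume that $\sF(\fa^c)=\sF$ outside $Z$ in a neighborhood of $x$. Put $t=\min\{s+1,\,n+s-q\}$ if $\dim Z=1$, and $t=n+s-q$ otherwise. If
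$$m>a+cp+\frac t{\varepsilon(L|_Z;x)},$$
then $\lambda$ is nonzero on $H^0(X,\sF\otimes L^m)$.
\end{prop}
\begin{proof}
{\bf Step 1: Choice of weights.} Suppose that $\dim Z>0$. Choose $t'>t$ and positive integers $r,p'$ with
$$r/p'<\varepsilon(L|_Z;x),\qquad m>a+cp+t'p'/r.$$
On the blow-up $\widetilde Z$ of $Z$ at $x$, the line bundle $L^{p'}\otimes\fm_x^r\sO_{\widetilde Z}$ is ample. After replacing $(r,p')$ by a multiple, it is globally generated, and its sections descend to $Z$ and extend to $X$. These extensions define an ideal $\fc\subset\sO_X$ such that $\fc\otimes L^{p'}$ is globally generated and
\begin{equation}\label{eq_c}
\fc\,\sO_{\widetilde Z}=\fm_x^r\sO_{\widetilde Z}.
\end{equation}
If $Z=\{x\}$, we omit $\fc$ and $t'$. In that case the proof ends in Step 2.

Apply (M1) to $\fa,\fm_x,I_Z,\fc$, and call the resulting divisors $A,H,H_Z,C$. A component $E_j$ occurs in $H$ if and only if $g(E_j)=\{x\}$, and it occurs in $H_Z$ if and only if $g(E_j)\subset Z$. Put $\Gamma=(t'/r)C$. For $\Xi\in\{0,t'H,\Gamma\}$ and $0<\delta\ll\eta\ll1$, define
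\begin{gather*}
\sS_-(\Xi)=\sS\big((c-\delta)A+\eta H+\Xi\big),\qquad
\sS_+(\Xi)=\sS\big((c-\delta)A+\eta H+\eta H_Z+\Xi\big),\\
\sG(\Xi)=\sS_-(\Xi)/\sS_+(\Xi),\qquad\sF_\pm=g_\ast\sS_\pm(0).
\end{gather*}
By \eqref{eq_frame}, each of $\sS_\pm(\Xi)$ is defined by vanishing conditions along the $E_j$. Along the components of $H_Z$, the conditions for $\sS_+(\Xi)$ are those for $\sS(cA+\Xi)$. Along the components of $H$, the same is true for $\sS_-(\Xi)$. Consequently $\sG(\Xi)$ is supported on the union $E'$ of the components of $H_Z$ which do not occur in $H$. For small $\eta$, (M3) gives
\begin{equation}\label{eq_van}
H^i(X,g_\ast\sS_\pm(\Xi)\otimes L^m)=0,\quad i>0,\ \Xi\in\{0,\Gamma\}.
\end{equation}

{\bf Step 2: Reduction to $\sF_-/\sF_+$.} We claim that $\sF_+\subset\sF(\fa^c)$ near $x$. A local section of $\sF_+$ satisfies the conditions defining $\sS(cA)$ along the components of $H_Z$, by Step 1. Along any other $E_j$, the conditions can be tested over $X\setminus Z$, where $\sF(\fa^c)=\sF$. This proves the claim, and so $\lambda(\sF_+)=0$.

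Suppose that $\lambda(\sF_-)=0$. This is the case when $Z=\{x\}$, because then $\sF_-=\sF_+$. By the minimality of $c$, $\lambda$ induces a nonzero functional on $\sF(\fa^{c-\delta})/\sF_-$. This sheaf is supported at $x$, and its sections lift by \eqref{eq_van}, so we are done.

From now on we assume that $\lambda$ induces a nonzero functional on the stalk at $x$ of $G=\sF_-/\sF_+$.

{\bf Step 3: Adjunction.} Let $E_j\subset E'$. The morphism $E_j\to Z$ lifts to $\widetilde Z$. By \eqref{eq_c}, $E_j$ is not a component of $C$, and $C|_{E_j}=rH|_{E_j}$. Since $E$ has simple normal crossings, every component of $E$ which meets $E_j$ has the same coefficient in $C$ and in $rH$. Hence $\Gamma=t'H$ near $E'$, and
$$\sG(\Gamma)=\sG(t'H).$$
The sheaves $g_\ast\sG(\Xi)$ are supported on $Z$. So (M2) gives exact sequences
\begin{equation}\label{eq_ses}
0\to g_\ast\sS_+(\Xi)\to g_\ast\sS_-(\Xi)\to g_\ast\sG(\Xi)\to0.
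\end{equation}
In particular $G=g_\ast\sG(0)$. Taking $\Xi=\Gamma$ and using \eqref{eq_van}, we get $H^1(X,g_\ast\sG(t'H)\otimes L^m)=0$.

Let $G'$ be the image of the natural map $g_\ast\sG(t'H)\to G$. This map is an isomorphism outside $x$. Therefore $G/G'$ is supported at $x$ and $H^1(X,G'\otimes L^m)=0$. Together with \eqref{eq_van}, this shows that both maps
$$H^0(X,\sF_-\otimes L^m)\to H^0(X,G\otimes L^m)\to G/G'$$
are surjective. It remains to prove that $\lambda(G')=0$.

{\bf Step 4: Vanishing of $\lambda$ on $G'$.} Suppose that $t=n+s-q$. Since $A\geq(\ord_x\fa)H$, we have $\sS_-(t'H)\subset\sS((n+s)H)$. By (M4), $\lambda$ vanishes on $g_\ast\sS_-(t'H)$, which maps onto $G'$ by \eqref{eq_ses}.

Suppose that $\dim Z=1$ and $t=s+1$. A general $\ell\in\fm_x$ generates the pullback of $\fm_x$ to the normalization of $Z$ at all points over $x$. Over a neighborhood of $x$, it thus generates $\sO_Y(-H)$ near $E'$. There the map $\sG(t'H)\to\sG(0)$ factors as
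$$\sG(t'H)\to\sG(0)\otimes\sO_Y(-(s+1)H)\simeq\sG(0)\xrightarrow{\ \ell^{s+1}\ }\sG(0).$$
So $G'_x\subset\ell^{s+1}G_x$, and again $\lambda(G')=0$.
\end{proof}

\section{Generation of the $S$-sheaf in codimension two}
Fix a closed subset $\Lambda\subset X$ of codimension at least $2$, and add its irreducible components to the family $\sB$ of Proposition \ref{prop_seshadri}. Let $Z\subset X$ be a subvariety of codimension $2$. We call $y\in Z$ a \emph{good point} of $Z$ if
\begin{itemize}
\item no member of $\sB$, except possibly $Z$ itself, contains $y$, and
\item $1/\varepsilon(L|_Z;y)\leq n-2$.
\end{itemize}
A member of $\sB$ different from $Z$ cannot contain $Z$. So by Theorem \ref{thm_EKL} a very general point of $Z$ is good. If $n=2$, every point $y$ is a good point of $\{y\}$.

\begin{thm}\label{thm_system}
Let $\sF$ be a multiplier system of level $a$ which has index at most $e$ on $U\setminus\Lambda$, where $U$ is Zariski open. Let $y\in U$ be a good point of $Z$.
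\begin{enumerate}
\item If $m>a+9\cdot3^sn^4e+(n+s)(n-2)$, then $\sF\otimes L^m$ generates $s$-jets at $y$.
\item If $n=2$ and $m>a+e+1$, then $\sF\otimes L^m$ is generated at $y$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Put $M=3^{s+1}e$. Choose a rational number $\rho>3Mn^4$ with $m>a+\rho+(n+s)(n-2)$. For $p$ large and divisible, the space
$$W=H^0\big(X,L^{p\rho}\otimes\fm_y^{(n+s)p}\big)$$
is nonzero because $\rho>n+s$, and we have
\begin{equation}\label{eq_p}
\frac{p\rho-q_0}{3n^2}\geq M(n^2p+n),\qquad\frac Me\cdot\frac{(np)^n}{n!\,(1+1/n)^n}>\binom{(n+s)p+n-1}n.
\end{equation}
The second inequality holds for large $p$ since $(1+1/n)^n<3$ and $(1+s/n)^n\leq3^s$. Let $\fa$ be the base ideal of $W\subset H^0(X,L^{p\rho})$.

We claim that $\sF(\fa^{1/p})=\sF$ outside $Z$ in a neighborhood of $y$. Otherwise the support of $\sF/\sF(\fa^{1/p})$ has an irreducible component $T$ with $y\in T\not\subset Z$. Then $\dim T>0$. Since $y$ is good, $T$ lies in no member of $\sB$. So we can choose distinct points $x_1,\dots,x_M\in T\cap U$ outside all members of $\sB$. By Proposition \ref{prop_seshadri}, Lemma \ref{lem_jets} and the first inequality in \eqref{eq_p}, the map
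$$H^0(X,L^{p\rho})/W\to\bigoplus_{i=1}^ML^{p\rho}\otimes\sO_X/(\fa+\fm_{x_i}^{n^2p})$$
is surjective. At each $x_i$ the system has index at most $e$ and $\sF(\fa^{1/p})\neq\sF$. Thus \eqref{eq_index} is not integrable there for $c=1/p$, and Lemma \ref{lem_colength} bounds each summand from below. On the other hand, the source has dimension at most $\binom{(n+s)p+n-1}n$. This contradicts the second inequality in \eqref{eq_p} and proves the claim.

Now let $\lambda$ be a nonzero functional on $\sF_y/\fm_y^{s+1}\sF_y$. Since $\ord_y\fa\geq(n+s)p$, its threshold $c$ satisfies $c\leq1/p$. By the claim, $Z$ satisfies the assumption of Proposition \ref{prop_lift}. Moreover $\fa\otimes L^{p\rho}$ is globally generated, and
$$a+c\,p\rho+\frac t{\varepsilon(L|_Z;y)}\leq a+\rho+(n+s)(n-2)<m.$$
Hence $\lambda$ is nonzero on a global section.

(2) Since $L^2\geq1$, there are integers $j<p$, with $p/j$ arbitrarily close to $1$, such that $H^0(X,L^p\otimes\fm_y^j)\neq0$. Let $\fa$ be the base ideal of this space. Let $\lambda$ be a nonzero functional on $\sF_y/\fm_y\sF_y$, with threshold $c$ and $q=c\ord_y\fa\leq2$. Then $cp\leq qp/j$.

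Let $Z'$ be the union of $\{y\}$ and of the curves through $y$ in the support of $\sF/\sF(\fa^c)$. Let $C$ be one of these curves. At a general point of $C$ the function \eqref{eq_index} is not integrable, so $c\ord_C\fa\geq1/e$ by H\"older's inequality. Since $\ord_y\fa\geq\ord_C\fa\cdot\mult_yC$, we get $\mult_yC\leq\lfloor eq\rfloor$. As $L\cdot C\geq1$, it follows that $1/\varepsilon(L|_{Z'};y)\leq\lfloor eq\rfloor$.

By Proposition \ref{prop_lift}, applied to $Z'$ with $p/j$ close to $1$, it suffices to check that
$$q+\min\{1,2-q\}\lfloor eq\rfloor\leq e+1\quad\text{for }0<q\leq2.$$
This is clear for $q\leq1$. For $q>1$ write $\lfloor eq\rfloor=e+i$ with an integer $i\geq0$, so that $q\geq1+i/e$. The function $q+(2-q)(e+i)$ is nonincreasing in $q$, and its value at $q=1+i/e$ is $e+1-(i^2-i)/e\leq e+1$.
\end{proof}

\begin{cor}\label{cor_S}
Let $\bV$ have index at most $e$. If $m\geq10\cdot3^sn^4e$, then $S(IC_X(\bV))\otimes L^m$ generates $s$-jets outside a closed subset of codimension at least $3$. If $n=2$ and $m\geq e+2$, it is globally generated.
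\end{cor}
\begin{proof}
Apply Theorem \ref{thm_system} to the system of Proposition \ref{prop_hodge}, with $U=X$, and note that $(n+s)(n-2)<3^sn^4$. The locus where the conclusion fails is closed and contains no subvariety of codimension $2$.
\end{proof}

\section{Applications to the relative Fujita conjecture}
\begin{thm}\label{thm_pluri}
Let $f:Y\to X$ have index at most $e$, and let $k\geq1$. If $m\geq10kn^4e$, then $f_\ast\omega_Y^{\otimes k}\otimes L^m$ is generated outside a closed subset of codimension at least $3$. If $n=2$ and $m\geq k(e+2)$, it is globally generated.
\end{thm}
\begin{proof}
We may assume that the torsion free sheaf $f_\ast\omega_Y^{\otimes k}$ is nonzero. Take $\Lambda$ from Proposition \ref{prop_geom}; it depends only on $f$. Let $y$ be a good point of a subvariety of codimension $2$. Put $\tau=9n^4e+n(n-2)$ for the first assertion and $\tau=e+1$ for the second.

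Following \cite{PS}, let $l$ be the least integer such that $f_\ast\omega_Y^{\otimes k}\otimes L^m$ is generated at $y$ for all $m\geq l$. Proposition \ref{prop_geom} gives a multiplier system of level $\frac{k-1}kl$ which agrees with $f_\ast\omega_Y^{\otimes k}$ near $y$. By Theorem \ref{thm_system}, $f_\ast\omega_Y^{\otimes k}\otimes L^m$ is generated at $y$ for all $m>\frac{k-1}kl+\tau$. The minimality of $l$ forces
$$l-1\leq\frac{k-1}kl+\tau,\qquad\text{that is,}\qquad l\leq k(\tau+1).$$
We have $\tau+1\leq10n^4e$ in the first case and $\tau+1=e+2$ in the second. We conclude as in Corollary \ref{cor_S}.
\end{proof}

\begin{cor}\label{cor_betti}
Let $f:Y\to X$ be any surjective morphism from a smooth projective variety, of relative dimension $d$. Let $b$ be the Betti number of degree $d+q$ of a general fibre. Then $R^qf_\ast\omega_Y\otimes L^m$ is generated outside codimension $3$ for $m\geq20n^4b^2$. If $n=2$, it is globally generated for $m\geq2b^2+2$.
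\end{cor}
\begin{proof}
If $R^qf_\ast\omega_Y\neq0$, it is the $S$-sheaf of the variation $R^{d+q}f_\ast\bR$ over the regular values of $f$ \cite{Kol86,Sai}. This variation has rank $b$ and an integral structure, and its local monodromies are quasi-unipotent. If an eigenvalue has order $N$, then Euler's function satisfies $\sqrt{N/2}\leq\phi(N)\leq b$. So the index is at most $2b^2$, and Corollary \ref{cor_S} applies.
\end{proof}

\section{Optimality of the bounds}
Fix $\mu\geq2$. Take a plane curve $F_\mu+F_{\mu+1}=0$, where $F_\mu$ and $F_{\mu+1}$ are general binary forms of the indicated degrees in affine coordinates. It is irreducible and rational, and its only singularity is an ordinary point $x$ of multiplicity $\mu$. Blow up $(\mu+1)^2+1$ of its smooth points. We get a surface $S$ on which the strict transform $C$ has $C^2=-1$.

Let $E_1$ be one of the exceptional curves, and choose $A$ ample with $A+E_1$ ample. Then $L_0=A+E_1+(A\cdot C)C$ satisfies $L_0\cdot C=1$, and it is ample by Nakai's criterion. Let $\sigma:\widetilde S\to S$ be the blow-up of $x$, with exceptional curve $E$. The strict transform $\widetilde C\simeq\bP^1$ has $\widetilde C^2=-1-\mu^2$ and meets $E$ in $\mu$ distinct points. We write $L_0$ also for its pullbacks.

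\begin{lem}\label{lem_ex}
For $j\leq\mu$, the restriction map
$$H^0(\widetilde S,K_{\widetilde S}+\widetilde C+jL_0)\to H^0(E,\sO_E(\mu-1))$$
is not surjective.
\end{lem}
\begin{proof}
The target restricts isomorphically to the $\mu$ points of $E\cap\widetilde C$. Restriction from $\widetilde S$ to these points factors through $H^0(\widetilde C,\sO_{\bP^1}(j-2))$, which has dimension less than $\mu$.
\end{proof}

\subsection{Dependence on the index}
\begin{prop}\label{prop_ex2}
Let $e\geq4$ and $\mu=\lfloor e/2\rfloor$. There is a variation $\bV$ of index at most $e$ on a Zariski open subset of $S$ such that $S(IC_S(\bV))\otimes L_0^m$ is not generated at $x$ for $m\leq e/4-2$.
\end{prop}
\begin{proof}
Put $b=\lfloor(\mu^2+1)/e\rfloor+1$. The class $\frac1e\widetilde C+bL_0$ is positive on $\widetilde C$, on $E$ and on all other curves, and its square is positive. So it is ample. For $r$ large and divisible, choose a general $D\in|r(\frac1e\widetilde C+bL_0)|$, and put
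$$\Delta=\Big(1-\frac1e\Big)\widetilde C+\frac1rD,\qquad N=\widetilde C+bL_0.$$
Since $r\Delta\in|rN|$, the line bundle $N$ has a metric which is flat outside $\Delta$ and has divisorial singularities $\Delta$. Let $\chi$ be the corresponding unitary local system of rank one. Regard $\bV=\chi\oplus\bar\chi$ as an $\bR$-polarized variation of weight one with $S(\bV)=N$.

The exponents of $\bV$ are the coefficients of $\Delta$, so $\bV$ has index at most $e$ on $S$. As $(\widetilde S,\Delta)$ is klt, (S1) gives
$$S(IC_S(\bV))=\sigma_\ast(\omega_{\widetilde S}\otimes N)=\omega_S(C)\otimes L_0^b\otimes\fm_x^{\mu-1}.$$
The fibre of this sheaf at $x$ is $H^0(E,\sO_E(\mu-1))$. By Lemma \ref{lem_ex}, generation fails whenever $m+b\leq\mu$. Finally,
$$\mu-b\geq\frac{e-1}2-\frac e4-\frac1e-1\geq\frac e4-2.\qedhere$$
\end{proof}

This $S$-sheaf is a direct summand of $f_\ast\omega_Y$, where $Y$ is a resolution of the cyclic cover defined by $r\Delta$. So for $e\geq20$ it also shows that Conjecture \ref{conj_PS} fails over surfaces without a hypothesis on the index.

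\subsection{Failure in codimension three}
Let $p:X=\bP(\sO_S\oplus L_0)\to S$, with tautological class $H$. The two summands give sections $w\in H^0(X,H)$ and $z\in H^0(X,H-L_0)$ without common zeros. The line bundle $L=H+L_0$ is ample. On $S_0=\{z=0\}\simeq S$ we have
\begin{equation}\label{eq_restr}
H|_{S_0}=0,\qquad L|_{S_0}=L_0,\qquad K_X|_{S_0}=K_S+L_0.
\end{equation}
Let $\Phi=p^{-1}(x)$, and let $x_0$ be the point $\Phi\cap S_0$.

\begin{prop}\label{prop_ex3}
There is an elliptic fibration $f:Y\to X$ of index $1$ such that $f_\ast\omega_Y\otimes L^m$ is not generated at $x_0$ for $m<\mu$. The associated variation of Hodge structure has unipotent monodromy around every prime divisor of $X$.
\end{prop}
\begin{proof}
The variety $\widetilde X=X\times_S\widetilde S$ is the blow-up of $X$ along $\Phi$. Choose $b\geq1$ such that $|\widetilde C+bL_0|$ is base point free on $\widetilde S$. Let $u_0,u_1$ be general sections of this line bundle, and let $\gamma$ be the equation of $\widetilde C$. On $\widetilde X$, consider the sections
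$$s_0=\gamma w^b+u_0z^b,\qquad s_1=u_1z^b$$
of $N=p^\ast\widetilde C+bH$. The divisor of $s_0$ is smooth: this is clear along $\gamma=z=0$, and follows from Bertini's theorem elsewhere. It has no common component with the divisor of $s_1$. By inversion of adjunction, $|s_0|^{-2(1-\eta)}|s_1|^{-2\eta}$ is locally integrable for small $\eta>0$. Hence the ideal $(s_0,s_1)$ has trivial multiplier ideal.

Take a general pencil of plane cubics. It has $12$ singular fibres, all nodal, and its Hodge bundle is $\sO_{\bP^1}(1)$. We choose the coordinate on $\bP^1$ so that the $12$ critical values correspond to smooth members of the pencil spanned by $s_0,s_1$. Pull the family of cubics back by the rational map $h=(s_0:s_1)$ on $X$. Let $f:Y\to X$ be a projective resolution of the result which is an isomorphism over its smooth locus.

At the generic point of a prime divisor $\Sigma\subset X$, the map $h$ is a morphism, and it is smooth if $h(\Sigma)$ is a critical value. So over this point $f^\ast\Sigma$ is reduced with normal crossings. Thus $f$ has index $1$, and the local monodromy around $\Sigma$ is unipotent.

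Let $X'\to\widetilde X$ be a log resolution of $(s_0,s_1)$ and of the $12$ members, with induced morphism $h':X'\to\bP^1$. For unipotent monodromy, the canonical extension of the Hodge bundle commutes with pullback. So the $S$-sheaf of our family on $X'$ is $\omega_{X'}\otimes h'^\ast\sO(1)$. Its direct image on $\widetilde X$ is $\omega_{\widetilde X}\otimes N\otimes\sI((s_0,s_1))=\omega_{\widetilde X}\otimes N$. Pushing forward to $X$, we find that $f_\ast\omega_Y$ is a line bundle tensored with $I_\Phi^{\mu-1}$, and that
$$H^0(X,f_\ast\omega_Y\otimes L^m)=H^0(\widetilde X,K_{\widetilde X}+N+mL).$$
The fibre of $f_\ast\omega_Y$ at $x_0$ is $H^0(E,\sO_E(\mu-1))$, where $E$ lies in the preimage $\widetilde S$ of $S_0$. Evaluation at $x_0$ is restriction to $E$, so it factors through restriction to $\widetilde S$. By \eqref{eq_restr},
$$(K_{\widetilde X}+N+mL)|_{\widetilde S}=K_{\widetilde S}+\widetilde C+(m+1)L_0.$$
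Lemma \ref{lem_ex} shows that the evaluation is not surjective when $m+1\leq\mu$.
\end{proof}

\end{document}
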